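\documentclass[11pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\defn}[1]{{\bfseries #1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\es}{\varnothing}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\UST}{\mathsf{UST}}
\newcommand{\LE}{\mathsf{LE}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\ts}{t_\star}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Vol}{Vol}
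\DeclareMathOperator{\harm}{hm}
\DeclareMathOperator{\fut}{fut}
\DeclareMathOperator{\rt}{root}
\DeclareMathOperator{\tr}{tr}

\title{The diameter of the uniform spanning tree of transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the diameter of the uniform spanning tree of a finite vertex-transitive graph, and the distance in it between two random vertices, are typically of the order of the mean length of the loop-erased random walk. Rescaled by this length, the trees are tight in the Gromov--Hausdorff--Prokhorov topology. Nothing is assumed about dimension, expansion or mixing. The results hold uniformly over all vertex-transitive graphs with $n$ vertices and degree at most $n^{1/2-\alpha}$, and over those of any degree that are also edge-transitive.
\end{abstract}

\section{Introduction}\label{sec:intro}

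Let $G$ be a finite connected graph on $n$ vertices and let $\cT$ be its \defn{uniform spanning tree} ($\UST$), with graph distance $d_\cT$. For independent uniform vertices $x,y$ put
\[
L=L(G)=\E\, d_\cT(x,y).
\]
This is the mean length of the loop-erased random walk from $x$ to $y$. We show that on vertex-transitive graphs, in any dimension, $L$ is the only macroscopic length of $\cT$. It gives the order of both the diameter and the typical distance, and $\cT$ is compact on this scale.

On the complete graph the diameter has order $\sqrt n$ \cite{Sze}, and the rescaled tree converges to the continuum random tree \cite{CRT}. The same picture has been established for high dimensional graphs by Peres and Revelle \cite{PR}, Michaeli, Nachmias and Shalev \cite{MNS}, and Archer, Nachmias and Shalev \cite{ArNS}. Alon, Nachmias and Shalev \cite{ANS} found that the order $\sqrt n$ persists on all graphs of linear minimal degree, however poorly they expand; see \cite{AS} for scaling limits of dense graphs. In all of these works a positive fraction of the random walk survives loop-erasure, so that lengths can be measured by time.

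This fails in dimension four and below. What is known there concerns Euclidean lattices: the finite dimensional distributions on the four dimensional torus \cite{Sch}, and tightness on $\ZZ^2$ \cite{BCK} and $\ZZ^3$ \cite{ACHS}. The last two results build on detailed theories of the loop-erased walk on those lattices. A general transitive graph has no such theory, and need not even have a dimension. Tori with unequal sides and Cayley graphs of finite Heisenberg groups pass through several dimensions as the scale grows. For such graphs Benjamini and Kozma \cite{BK} conjectured that $L\ge c\sqrt n$, and Cai \cite[Theorem 1.2]{Cai} has recently proved that every vertex-transitive graph satisfies
\begin{equation}\label{eq:cai}
L\ge \sqrt n-1.
\end{equation}
This bound on the mean does not say whether typical distances are comparable to $L$, or whether $\cT$ has branches much longer than $L$. We answer both questions.

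For a vertex-transitive graph $G=(V,E)$ let $\kappa=\kappa(G)$ be the maximum of $|E|/|O|$ over the orbits $O\subseteq E$ of its automorphism group. Every orbit touches every vertex, so $\kappa$ is at most the degree. If $G$ is edge-transitive then $\kappa=1$.

\begin{theorem}\label{thm:main}
For any $\alpha\in(0,1/2)$ and $\eps\in(0,1)$ there exists $C=C(\alpha,\eps)<\infty$ with the following property. If $G$ is a connected vertex-transitive graph on $n\ge2$ vertices with $\kappa(G)\le n^{1/2-\alpha}$, and $(x,y)$ is a uniform pair of distinct vertices, then
\[
\pr\big(C^{-1}L\le d_\cT(x,y)\le \diam(\cT)\le CL\big)\ge 1-\eps .
\]
Moreover, $\pr(\diam(\cT)\ge zL)\le 2e^{-cz}$ for all $z>0$, where $c=c(\alpha)>0$.
\end{theorem}

Together with \eqref{eq:cai}, this shows that on these graphs the Benjamini--Kozma bound holds with high probability and not only in expectation. Our second result says that a bounded number of loop-erased walks describe the whole tree at scale $L$. Let $\mu$ be the uniform probability measure on $V$.

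\begin{theorem}\label{thm:tight}
For any $\alpha\in(0,1/2)$ and $\eps\in(0,1)$ there exists $k=k(\alpha,\eps)$ such that for every graph as in Theorem \ref{thm:main}, with probability at least $1-\eps$, all of $\cT$ lies within distance $\eps L$ of the subtree spanned by $k$ independent uniform vertices.

Consequently, the laws of the spaces $(\cT,d_\cT/L,\mu)$ over all these graphs are tight in the Gromov--Hausdorff--Prokhorov (GHP) topology. Along any sequence of such graphs with $n\to\infty$, convergence in law of the rescaled distances between finitely many uniform vertices implies GHP convergence in law.
\end{theorem}

In particular, every sequence of finite connected vertex-transitive graphs of bounded degree with $n\to\infty$ has a subsequence along which the $\UST$ has a compact scaling limit. By Theorem \ref{thm:main} the mass measure of the limit has no atoms.

\begin{remark}
Transitivity cannot be dropped. If a path of length $n^{2/3}$ is attached to $K_n$, then $L$ remains of order $\sqrt n$. We expect the bound on $\kappa$ to be unnecessary, but we have not been able to remove it. It is used only to ensure that certain embeddings of $G$ have small jumps.
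\end{remark}

\subsection{Preliminaries}\label{sec:prelim}

From now on $G=(V,E)$ is a connected simple vertex-transitive graph of degree $\Delta$, and $o$ is a uniform vertex independent of everything else. Both theorems are trivial for bounded $n$, so we take $n$ to be large. We write $|\gamma|$ for the number of edges of a path or tree $\gamma$, and $\#A$ for the number of vertices in $A$. Constants $c,C$ may change from line to line and never depend on $G$.

\paragraph{Random walk.} Let $X$ be the continuous time simple random walk with jump rate one. Its generator is $-\cL$, where $\cL=I-P$ has eigenvalues $0=\lambda_1<\lambda_2\le\dots\le\lambda_n$. The \defn{relaxation time} is $\trel=1/\lambda_2\le n^3$. Inner products are taken with respect to counting measure, and $\cE(f)=\langle f,\cL f\rangle$. We write $p_t(x,y)$ for the heat kernel and $p_t=p_t(x,x)=\max_y p_t(x,y)$. The hitting time of $S$ is $\tau_S$, and $\xi_t$ is an independent exponential time of mean $t$, with $\xi_\infty=\infty$.

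Let $\sG_t=(\cL+1/t)^{-1}$. For $x\in S\subseteq V$ define
\[
e^t_S(x)=\sum_{y\in V}\pr_y(\tau_S<\xi_t,\ X_{\tau_S}=x),\qquad \Vol_t(S)=e^t_S(S).
\]
The \defn{volume} $\Vol_t$ is increasing and submodular, and $e_S^t(A)\le\Vol_t(A)$ for $A\subseteq S$. By reversibility $e^t_S/t$ is the equilibrium measure of $S$ for the walk killed at time $\xi_t$. Hence $e_S^t$ increases with $t$, while $e_S^t/t$ decreases, and
\begin{equation}\label{eq:cap}
\sG_te^t_S(y)=t\,\pr_y(\tau_S<\xi_t),\qquad \frac{t}{\Vol_t(S)}=\min_\sigma\,\langle\sigma,\sG_t\sigma\rangle .
\end{equation}
The minimum is over probability measures on $S$ and is attained at $e_S^t/\Vol_t(S)$.

The \defn{harmonic measure} is $\harm_S=e_S^\infty/n$. Let $\cL^+$ be the pseudoinverse of $\cL$. The function $\cL^+\harm_S$ is constant on $S$, with value $\E_o\tau_S/n$, so $\harm_S$ minimizes $\langle\sigma,\cL^+\sigma\rangle$. We will use the decomposition
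\begin{equation}\label{eq:split}
\cL^+=\sG_t+\sK_t-\tfrac tn\ind\ind^{\mathsf T},
\end{equation}
where $\sK_t$ vanishes on constants and has eigenvalues $1/(\lambda_j(1+\lambda_jt))$ for $j\ge2$.

Define the \defn{mass} $m(t)$ by
\begin{equation}\label{eq:mass}
\frac1{m(t)}=\frac1n\sum_{j=1}^n\frac1{(1+\lambda_jt)^2}=\frac{\sG_t^2(x,x)}{t^2}=\frac1{t^2}\int_0^\infty ve^{-v/t}p_v\,dv .
\end{equation}
Then $m(t)$ increases, $m(t)/t^2$ decreases, and $m(t)\le\min\{n,(1+t)^2\}$. Let $\ts$ be the solution of $m(\ts)=4n/5$. Thus
\begin{equation}\label{eq:tstar}
\sum_{j\ge2}(1+\lambda_j\ts)^{-2}=\tfrac14,\qquad \trel\le\ts\le n^4,\qquad \ts\ge c\sqrt n .
\end{equation}
Up to constants, $\ts$ is the intersection time of \cite{PSSS}.

\paragraph{Forests.} As in \cite{Wil,PR,ANS,Cai}, we add a vertex $\partial$ in order to kill the walk. Let $t\in(0,\infty]$ and $S\subseteq V$, with $S\neq\es$ if $t=\infty$. Give the edges of $G$ conductance $1/\Delta$, join every vertex to $\partial$ with conductance $1/t$, and identify $S$ with $\partial$. The edges of $G$ in the weighted $\UST$ of this network form a forest $F_t^S$. Each of its trees has one \defn{root}, which either lies in $S$ or was joined to $\partial$. The \defn{future} $\fut(x)$ is the path from $x$ to $\rt(x)$. Given the edges of $F^S_t$, the roots of the trees avoiding $S$ are independent and uniform in their trees.

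We write $F_t=F_t^\es$. Let $T_o$ be the tree of $o$ in $F_t$, let $\eta_t$ be the future of $o$, and let $\ell(t)=\E|\eta_t|$. Given $T_o$, the two ends of $\eta_t$ are independent uniform vertices of $T_o$. As $t\to\infty$ the forest $F_t$ converges in law to $\cT$ with a uniform root, so we set $\ell(\infty)=L$. We use three standard facts, for which see \cite[Chapters 4 and 10]{LP}.
\begin{itemize}
\item \defn{Wilson's algorithm} \cite{Wil}. The future of $x$ in $F_t^S$ has the law of the loop-erasure $\LE(X[0,\tau_S\wedge\xi_t])$ of a walk from $x$. Given this path $\gamma$, the rest of the forest is $F_t^{S\cup\gamma}$.
\item \defn{The Aldous--Broder algorithm} \cite{Ald,Bro}. The \defn{first entrance tree} of a walk consists of the edges by which it first enters each new vertex. A walk from $x$ can be coupled with $F_t^S$ so that the first entrance tree of $X[0,\tau_S\wedge\xi_t]$ is contained in $F_t^S$ and contains $\fut(x)$.
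\item \defn{Domination}. For $s\le t$ there are couplings of the edge sets with $F_s^S\subseteq F_t^S$, and with $F_t\subseteq\cT$.
\end{itemize}
Apart from \eqref{eq:cai}, we quote two further results.

\begin{lemma}[{Lyons, Peres and Schramm \cite[Lemma 1.2 and Remark 1.3]{LPS}}]\label{lem:lps}
Independent killed Markov chains $X,Y$ with the same transition probabilities and arbitrary starting points satisfy $\pr(\LE(Y)\cap X\ne\es)\ge2^{-8}\,\pr(Y\cap X\neq\es)$.
\end{lemma}

\begin{theorem}[{Tessera and Tointon \cite[Corollary 2.8]{TT}}]\label{thm:tt}
For every $\delta>0$ there is $A<\infty$ such that in a connected vertex-transitive graph with $n$ vertices and diameter $D\ge\max\{A,n^\delta\}$, the balls of integer radius $R\in[1,D]$ have at least $A^{-1}(R/D)^An$ vertices.
\end{theorem}

\subsection{Proof outline and organization}

We measure length by $h(t)$, the mean height of the first entrance tree of $X[0,t]$. Section \ref{sec:regular} shows that if $h$ grows at least like a power up to time $t$, then the trees of $F_t$ are compact at scale $h(t)$ and their long branches carry mass. The argument is a chaining over Wilson's algorithm in the tradition of \cite{Schramm,BCK,ACHS}, with Lemma \ref{lem:hit} taking the place of a Beurling estimate.

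The main task is to prove that $h$ does grow like a power all the way to $\ts$. This is done in Section \ref{sec:growth}. We look at a time $t$ maximizing $h(t)/t^b$ for a small $b$, so that Section \ref{sec:regular} applies at $t$. We then show that the path between two random vertices of $\cT$ is much longer than $h(t)$, unless $t$ is comparable to $\ts$. On lattices, comparisons of this kind rest on separation lemmas. We replace these by two inequalities for spanning forests (Lemmas \ref{lem:twoarm} and \ref{lem:transfer}) and an intermediate value argument for harmonic measure. The theorems are deduced in Section \ref{sec:proof}.

\section{Forests at regular times}\label{sec:regular}

Let $H(t)$ be the largest distance from $X_0$ in the first entrance tree of $X[0,t]$, and let $h(t)=\E H(t)$. Then $H(\infty)$ has the law of $\max_xd_\cT(o,x)$, and $\ell(t)\le h(\infty)$ for every $t\le\infty$.

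\begin{definition}
A time $t<\infty$ is \defn{$a$-regular} if $h(s)\le(s/t)^ah(t)$ for all $s\le t$. An edge of $F_t$ is \defn{$\delta$-thick} if deleting it splits its tree into two parts with at least $\delta m(t)$ vertices each.
\end{definition}

Let $v_1,\dots,v_n$ be an independent uniform ordering of $V$. In a forest $F_u^{S_0}$ we write $S_k$ for the union of $S_0$ and the futures of the vertices $v_i$ with $i\le k$. In particular $S_k=V$ for $k\ge n$. The goal of this section is the following.

\begin{theorem}\label{thm:regular}
For any $a,\eps\in(0,1)$ there exist $k<\infty$ and $\delta>0$ with the following properties.
\begin{enumerate}
\item[(1)] Suppose that $h(s)\le(s/\ts)^aM$ for all $s\le\ts$, and let $S_0\ne\es$. With probability at least $1-\eps$, every future in $F_\infty^{S_0}$ reaches $S_k$ within $\eps M$ steps.
\item[(2)] Suppose that $t\ge1/\delta$ is $a$-regular. With probability at least $1-\eps$, the tree $T_o$ of $F_t$ has at most $m(t)/\delta$ vertices, has diameter at most $h(t)/\delta$, and contains a path of at least $\delta h(t)$ edges, all of them $\delta$-thick.
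\end{enumerate}
\end{theorem}

\subsection{Heights and volumes}

\begin{lemma}\label{lem:height}
The function $h$ is continuous, increasing and subadditive, and $1-e^{-t}\le h(t)\le t$. For $1\le t\le\infty$ and $z>0$,
\[
\pr(H(t)\ge zh(t))\le2e^{-cz},\qquad \pr(H(t)<zh(t))\le2z+e^{-t}.
\]
Furthermore, $\E|\eta_t|^2\le Ch(t)^2$ for $1\le t<\infty$.
\end{lemma}

\begin{proof}
Let $\sigma$ be a stopping time and let $H'$ be the height process of the walk after time $\sigma$. By transitivity $H'$ is a copy of $H$ independent of the past. A vertex first visited after $\sigma$ has the same first entrance edge for both walks, so $H(\sigma+t)\le H(\sigma)+H'(t)$. This gives subadditivity, and the other properties of $h$ are clear.

Since $H$ increases by unit steps, taking $\sigma$ to be the first time that $H=i$ gives
\[
\pr(H(t)\ge i+j)\le\pr(H(t)\ge i)\,\pr(H(t)\ge j)
\]
for integers $i,j\ge1$. With $i=\lceil2h(t)\rceil\le4h(t)$ we get the upper tail. Summing a geometric series gives $h(t)\le i/\pr(H(t)<i)$ for every $i$, and the lower tail follows with $i=\lceil zh(t)\rceil$ if $zh(t)\ge1$. Otherwise we use $\pr(H(t)=0)=e^{-t}$. Finally, $|\eta_t|$ is dominated by $H(\xi_t)$ by the Aldous--Broder algorithm.
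\end{proof}

The next estimates are of a familiar kind; compare \cite{PSSS} and \cite[Proposition 5.2]{Cai}.

\begin{lemma}\label{lem:vol}
\textup{(1)} We have $m(t)/2\le\E\Vol_t(X[0,\xi_t])\le16m(t)$. Consequently
\[
2^{-9}m(t)\le\E\Vol_t(\eta_t)=\E\#T_o\le16m(t),\qquad \E\Vol_t(X[0,s])\le C\frac ts\,m(s)\quad(s\le t).
\]
\textup{(2)} Let $f$ be an increasing, subadditive, automorphism invariant set function with $f(\es)=0$. Let $\zeta$ be a deterministic or an independent exponential time. Then $Y=f(X[0,\zeta])$ satisfies $\E Y^j\le j!(\E Y)^j$ for all $j\geq1$.
\end{lemma}

\begin{proof}
(1) Write $\sG=\sG_t$, $Q=t^2/m(t)$ and $R=X[0,\xi_t]$, and let $\nu$ be the occupation measure of $R$. Then $\E\langle\nu,\sG\nu\rangle=2tQ$. By \eqref{eq:cap} we have $\Vol_t(R)\ge t\xi_t^2/\langle\nu,\sG\nu\rangle$, and Cauchy--Schwarz gives the lower bound.

For $z\in R$ let $U_z=\int_{\tau_z}^{\xi_t}\sG(z,X_v)\,dv$. Given the past at time $\tau_z<\xi_t$, its mean is $Q$ and its second moment is $2\sum_x\sG(z,x)^2\,\sG^2(x,z)\le2Q^2$. So $U_z\ge Q/2$ with conditional probability at least $1/8$. Let $R'$ be the set of such $z$. By submodularity, $\Vol_t(R')$ is at least the sum over $z\in R'$ of the increments of $\Vol_t(X[0,\cdot])$ at the times $\tau_z$. Hence $\E\Vol_t(R')\ge\E\Vol_t(R)/8$. On the other hand, $\frac Q2\Vol_t(R')\le\langle e^t_{R'},\sG\nu\rangle\le t\xi_t$ by \eqref{eq:cap}. This proves the upper bound. The consequences follow from Lemma \ref{lem:lps}, Wilson's algorithm and the bound $\Vol_t\le(t/s)\Vol_s$.

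(2) This is the usual argument of Khasminskii and Garsia. Put $A_v=f(X[0,v\wedge\zeta])$ and $A_{0-}=0$. Then $Y^j\le j\int(Y-A_{v-})^{j-1}dA_v$. At a jump time $v$ we have $Y-A_{v-}\le f(X[v,\zeta])$, which given the past is stochastically dominated by $Y$. Hence $\E Y^j\le j\,\E Y^{j-1}\,\E Y$.
\end{proof}

\subsection{Hitting the futures of random vertices}

\begin{lemma}\label{lem:hit}
Consider $F_u^{S_0}$ and an independent walk started at $o$. For every finite $s\le u$, every $k$ and every $z\ge1$,
\[
\pr(\tau_{S_k}>zs)\le Ce^{-cz}+Cze^{-ckm(s)/n},
\]
where $c$ and $C$ are absolute constants.
\end{lemma}

\begin{proof}
Let $\mathcal F_k$ be generated by $v_1,\dots,v_k$ and their futures, and let $g_k(x)=\pr_x(\xi_s<\tau_{S_k}\mid\mathcal F_k)$. We will show that for every $x$,
\begin{equation}\label{eq:drift}
\E[g_k(x)-g_{k+1}(x)\mid\mathcal F_k]\ge c\,m(s)/n\qquad\text{whenever }g_k(x)\ge3/4 .
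\end{equation}
Since $g_k(x)$ decreases in $k$ and lies in $[0,1]$, the conditional expected number of further steps until it falls below $3/4$ is then always at most $Cn/m(s)$. Hence $\pr(g_k(x)\ge3/4)\le2e^{-ckm(s)/n}$. From a vertex with $g_k<3/4$ the walk hits $S_k$ within time $3s$ with probability at least $1/4-e^{-3}>1/5$. The lemma follows by inspecting the walk at the multiples of $3s$, at each of which its position is uniform.

To prove \eqref{eq:drift}, fix $S=S_k$ and $g=g_k$. Say that a walk \emph{survives} if $\xi_s<\tau_S$. Let $X$ start at $x$ and put $R=X[0,\xi_s]$. The left side of \eqref{eq:drift} is at least
\[
\frac1n\sum_y\pr(X\text{ survives and the future of $y$ in $F^S_u$ meets }R).
\]
Couple $F_s^S\subseteq F_u^S$, and then choose the roots of $F^S_s$. If the tree of $y$ in $F_s^S$ avoids $S$ and has root $y'$, then the path from $y$ to $y'$ is covered by the futures of $y$ and $y'$ in $F_u^S$. As $y'$ is uniform in that tree, the last sum is at least one half of
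\[
\sum_y\pr(X,Y\text{ survive},\ \LE(Y)\cap R\ne\es)\ \ge\ 2^{-8}\sum_y\pr(X,Y\text{ survive},\ Y\cap R\ne\es).
\]
Here $Y$ is an independent walk from $y$ killed at its own time $\xi_s$, and we applied Lemma \ref{lem:lps} to the walks conditioned to survive. It remains to bound the sum on the right from below by $cm(s)$.

Let $\sigma\le\tau_S$ be the first time that $g(X)<1/2$, and let $R'=X[0,\sigma\wedge\xi_s)$. Given $R'$, put $w(y)=\pr_y(\tau_{R'}<\xi_s\wedge\tau_S)$ and $w_0(y)=\pr_y(\tau_{R'}<\xi_s)$. The functions $g,w$ vanish on $S$. Also $(\cL+1/s)g=1/s$ off $S$, and $(\cL+1/s)w=0$ off $S\cup R'$. Finally $w\le w_0$, with equality on $R'$. Therefore
\[
\sum_yw(y)=s\sum_{y\in R'}g(y)\,(\cL+1/s)w(y)\ge\frac s2\sum_{y\in R'}(\cL+1/s)w_0(y)=\frac12\Vol_s(R').
\]
After hitting $R'$ the walk $Y$ survives with probability at least $1/2$. Likewise, whenever $R'$ gains a vertex, $X$ survives with conditional probability at least $1/2$. So our sum is at least
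\[
\tfrac14\E[\Vol_s(R');\,X\text{ survives}]\ge\tfrac18\E\Vol_s(R').
\]
Now $\pr(\sigma<\xi_s)\le2(1-g(x))\le1/2$. Subadditivity and the Markov property at $\sigma$ give $\E\Vol_s(R)\le\E\Vol_s(R')+\frac12\E\Vol_s(R)$. By Lemma \ref{lem:vol} we conclude that $\E\Vol_s(R')\ge m(s)/4$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:regular}}

\begin{claim}\label{cl:chain}
For any $a,\eps\in(0,1)$ there is $\Lambda\ge1$ with the following property. Let $3\le t\le u\le\infty$ with $t$ finite, suppose that $h(s)\le(s/t)^aM$ for all $s\le t$, and put $k=\lceil\Lambda n/m(t)\rceil$. Then there is a random set of \emph{bad} vertices, of expected size at most $\eps n/m(t)$, such that in every tree of $F_u^{S_0}$ without bad vertices, each future reaches $S_k$ or ends within $\eps M$ steps.
\end{claim}

\begin{proof}
For $j\ge1$ put $k_j=\lceil8^jn/m(t)\rceil$, $s_j=2^{-j}t$ and $r_j=j^42^{-aj}M$. We only consider levels $j$ with $k_j<n$. For these $8^j<m(t)\le t^3$, so $s_j\ge1$. Moreover $k_jm(s_j)/n\ge2^j$ and $r_j\ge j^2h(j^2s_j)$. Given $S_{k_j}$, apply the Aldous--Broder algorithm from $o$. By Lemmas \ref{lem:height} and \ref{lem:hit}, the probability that $\fut(o)$ neither reaches $S_{k_j}$ nor ends within $r_j$ steps is at most
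\[
\pr(\tau_{S_{k_j}}>j^2s_j)+\pr(H(j^2s_j)>r_j)\le Ce^{-cj^2}.
\]
Call $v_i$ $j$-bad if $k_j<i\le k_{j+1}$ and its future has this property. The expected number of $j$-bad vertices is at most $Ck_{j+1}e^{-cj^2}$.

A vertex of $S_{k_{j+1}}\setminus S_{k_j}$ lies on the future of some $v_i$ in its own tree with $k_j<i\le k_{j+1}$. Unless $v_i$ is $j$-bad, the future of that vertex reaches $S_{k_j}$ or ends within $r_j$ steps. So it suffices to take $\Lambda=8^{j_0}$ for a large $j_0=j_0(a,\eps)$, and to call a vertex bad if it is $j$-bad for some $j\ge j_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:regular}]
Part (1) is Claim \ref{cl:chain} with $t=\ts$, $u=\infty$ and $\eps/2$ in place of $\eps$.

For part (2) write $m=m(t)$ and $r=\eps^2h(t)/16$. It suffices to bound the failure probability by a constant multiple of $\eps$. Apply Claim \ref{cl:chain} to $F_t$, with $M=h(t)$ and $\eps^2/16$ in place of $\eps$, and call the $v_i$ with $i\le k$ \emph{samples}. By Lemma \ref{lem:vol}, $\pr(\#T_o>16m/\eps)\le\eps$. Since $o$ is uniform, any random set $Z$ independent of $o$ jointly with the forest satisfies
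\[
\pr(\#T_o\le16m/\eps,\ T_o\cap Z\neq\es)\le\frac{16m}{\eps n}\,\E\#Z .
\]
Apply this to the bad vertices, and to the samples whose futures are longer than $h(t)/(4\delta)$. The latter set has expected size at most $Ck\delta$. For small $\delta$ we get, with probability at least $1-3\eps$, that $T_o$ has no bad vertex and satisfies the two upper bounds.

The diameter of $T_o$ stochastically dominates $H(\xi_t)$. By Lemma \ref{lem:height}, for large $t$ it is at least $\eps h(\eps t)\ge8r$ with probability at least $1-4\eps$. Choose a longest path of $T_o$, as a function of its edges, and remove $\lfloor r\rfloor$ edges from each end. The first and last edges of the remaining path cut off two disjoint parts $A_1,A_2$ of $T_o$, which contain the two original ends. If $T_o$ has no bad vertex, then each $A_i$ contains a sample or the root. Indeed, otherwise the future of the end lying in $A_i$ would need more than $r$ steps to reach $S_k$ or the root.

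Given $T_o$, if $\#A_1<\delta m$ then the probability that both parts contain a sample or the root is at most
\[
\#A_1\,\frac kn+\frac{\#A_1}{\#T_o}\cdot\#A_2\,\frac kn\le4\Lambda\delta .
\]
The same holds for $A_2$. When both parts have at least $\delta m$ vertices, all edges of the remaining path are $\delta$-thick, and there are at least $6r$ of them. Taking $\delta$ small finishes the proof.
\end{proof}

\section{Polynomial growth of the height}\label{sec:growth}

In this section we prove that the hypothesis of Theorem \ref{thm:regular}(1) holds with $M$ of order $h(\infty)$.

\begin{theorem}\label{thm:growth}
For every $\alpha\in(0,1/2)$ there exist $b\in(0,1)$ and $C<\infty$ such that if $\kappa\le n^{1/2-\alpha}$, then
\[
h(s)\le C(s/\ts)^b\,h(\infty)\qquad\text{for all }s\le\ts .
\]
\end{theorem}

Sections \ref{sec:ineq} and \ref{sec:embed} contain the tools. Sections \ref{sec:below} and \ref{sec:above} treat regular times below and above the relaxation time, and Section \ref{sec:growthproof} combines the two cases.

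\subsection{Two inequalities for spanning forests}\label{sec:ineq}

For $S\ne\es$ let $\psi(S)$ be the probability that two independent uniform vertices $x,y$ have different roots in $F^S_\infty$. The first inequality says that when the roots differ, they are about as well separated as independent samples of harmonic measure. Its proof exchanges the tails of two walks, as in Fomin's identity \cite{Fom} and in \cite{LPS}. A positive semidefinite kernel of similar form, for three branches, is central to \cite{Cai}.

\begin{lemma}\label{lem:twoarm}
Let $S=A\sqcup B$ and $\theta=\min\{\harm_S(A),\harm_S(B)\}$. The probability that exactly one of $\rt(x),\rt(y)$ lies in $A$ is at least $\theta\,\psi(S)$.
\end{lemma}

\begin{proof}
Let $X,Y$ be independent walks from $x,y$ stopped at $S$. Let $\mathcal I$ be the event that $Y$ meets $\LE(X)$ outside $S$. On $\mathcal I$ let $z$ be the first vertex along $\LE(X)$ that $Y$ visits, and let $\gamma$ be the part of $\LE(X)$ strictly before $z$. Cut $X$ just after its last visit to $\gamma$, or at time zero if $\gamma$ is empty. Cut $Y$ at its first visit to $z$. For given $(\gamma,z)$, the only constraint on either tail is that it runs from $z$ to $S$ avoiding $\gamma$. Thus the two endpoints are conditionally independent and identically distributed. It follows that the matrix
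\[
\harm_S(v)\harm_S(w)-q(v,w),\qquad\text{where}\quad q(v,w)=\pr(\mathcal I^c,\ X\text{ ends at }v,\ Y\text{ ends at }w),
\]
is symmetric and positive semidefinite. Assume that $\theta=\harm_S(A)>0$. Testing against $(1-\theta)\ind_A-\theta\ind_B$ gives
\[
(1-\theta)^2q(A,A)+\theta^2q(B,B)\le2\theta(1-\theta)\,q(A,B),
\]
and so $q(S,S)\le2q(A,B)/\theta$. By Wilson's algorithm $\psi(S)\le q(S,S)$, and $2q(A,B)$ is the probability in the statement.
\end{proof}

For a path $S$ with intrinsic distance $d_S$, and for $u\le\infty$, define
\[
\Theta_u(S)=\frac1{\Vol_u(S)}\sum_{x,y\in V}\E\big[d_S(\rt(x),\rt(y));\ \rt(x),\rt(y)\in S\big],
\]
where roots are taken in $F_u^S$. The second inequality turns the length that long paths spend inside a planted copy of $\eta_t$ into a lower bound on $\ell(u)$.

\begin{lemma}\label{lem:transfer}
For $t<\infty$, $t\le u\le\infty$ and $N>0$,
\[
\E\big[\Theta_u(\eta_t);\ \Vol_t(\eta_t)\le N\big]\le2N\,\ell(u).
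\]
\end{lemma}

\begin{proof}
By taking limits we may assume that $u<\infty$. For a subtree $S$ of $G$ let
\[
W_t(S)=t^{-1}\Delta^{-|S|}\,\frac{\det(\cL+1/t)_{V\setminus S}}{\det(\cL+1/t)} .
\]
By the matrix-tree theorem, this is the probability that $S\subseteq F_t$ and that a specified vertex of $S$ is a root. For subtrees $S\subseteq U$, the ratio $W_t(U)/W_t(S)$ is the probability that $F_t^S$ contains the edges of $U$ outside $S$. Summing over the path from the root to $S$ gives
\begin{equation}\label{eq:contain}
\pr(S\subseteq F_t)=W_t(S)\Vol_t(S).
\end{equation}
Put $\omega=W_t/W_u$. Domination and \eqref{eq:contain} give $\omega(S)\le\Vol_u(S)/\Vol_t(S)$. Expanding the logarithms of the determinants shows that $\log\omega(S)$ is an affine function of $\#S$ plus
\[
\sum_{j\ge1}\frac{(1+1/u)^{-j}-(1+1/t)^{-j}}{j}\,\tr\big((P_{V\setminus S})^j\big).
\]
This is a nonnegative combination of indicators that a closed walk avoids $S$. So $\log\omega$ is a supermodular function of the vertex set.

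In the definition of $\Theta_u(S)$, the futures of $x,y$ and the segment of $S$ between their roots form a path $\gamma$ from $x$ to $y$. Hence $n$ times the left side of the lemma equals
\[
\sum_{S,\gamma}|S\cap\gamma|\;\frac{\omega(S)\,W_u(S\cup\gamma)}{\Vol_u(S)} .
\]
The sum is over oriented paths $S,\gamma$ such that $\Vol_t(S)\le N$, the union $S\cup\gamma$ is a tree, and $S\cap\gamma$ has an edge. By the two properties of $\omega$,
\[
\frac{\omega(S)W_u(S\cup\gamma)}{\Vol_u(S)}
\le\frac{\omega(S\cap\gamma)}{\Vol_u(S\cap\gamma)}\cdot\frac{W_t(S\cup\gamma)}{\omega(\gamma)}
\le\frac{W_u(\gamma)}{\Vol_t(S\cap\gamma)}\cdot\frac{W_t(S\cup\gamma)}{W_t(\gamma)} .
\]
Fix $\gamma$ and write $e_i=e^t_\gamma(\gamma_i)$. A path $S$ with $S\cap\gamma=\gamma[i,j]$ is determined by an orientation and two disjoint paths that first meet $\gamma$ at $\gamma_i$ and at $\gamma_j$. By Wilson's algorithm in $F_t^\gamma$, the sum of $W_t(S\cup\gamma)/W_t(\gamma)$ over these $S$ is at most $2e_ie_j$. Also $e_i+\dots+e_j\le\Vol_t(S\cap\gamma)\le N$. So a fixed edge $(\gamma_l,\gamma_{l+1})$ contributes at most $2W_u(\gamma)$ times
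\[
\sum_{i\le l<j}\frac{e_ie_j}{e_i+\dots+e_j}\,\ind_{\{e_i+\dots+e_j\le N\}}\le\iint_{v,w\ge0,\ v+w\le N}\frac{dv\,dw}{v+w}=N .
\]
Since $\sum_\gamma|\gamma|W_u(\gamma)=n\,\ell(u)$, the lemma follows.
\end{proof}

\subsection{Embeddings and a heat kernel bound}\label{sec:embed}

We use equivariant maps into Euclidean space, following Lee and Peres \cite{LeeP}. For a real function $\phi$ let $f(x)=\phi(\cL)\ind_x\in\mathbb R^V$. By transitivity, for every $x$ we have $|f(x)|^2=\frac1n\sum_j\phi(\lambda_j)^2$ and
\[
\Gamma_f:=\frac1\Delta\sum_{y\sim x}|f(x)-f(y)|^2=\frac2n\sum_j\lambda_j\phi(\lambda_j)^2,\qquad D_f:=|\cL f(x)|^2=\frac1n\sum_j\lambda_j^2\phi(\lambda_j)^2 .
\]
The squared increment of $f$ is constant on each orbit of edges, so it never exceeds $\kappa\Gamma_f$. The martingale part of $f(X)$ therefore has quadratic variation at time $s$ with mean $\Gamma_fs$ and variance at most $\kappa\Gamma_f^2s$. The Burkholder--Davis--Gundy inequality in Hilbert space gives
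\begin{equation}\label{eq:moment}
\E\big[\diam f(X[0,s])^4\big]\le C(\Gamma_fs+D_fs^2)^2\qquad\text{for }s\ge\kappa .
\end{equation}
Let $\Phi$ be the map for which $\phi$ is a multiple of the indicator of $\lambda_2$, normalized by $\Gamma_\Phi=1$. Then $\cL\Phi=\Phi/\trel$, $|\Phi|^2=\trel/2$, $D_\Phi=1/(2\trel)$ and $\sum_x\Phi(x)=0$. Write $d_\Phi(x,y)=|\Phi(x)-\Phi(y)|$.

\begin{claim}\label{cl:smallball}
If $t\le\trel$ and $\rho\ge\sqrt\kappa$, then $\pr(d_\Phi(X_0,X_{\xi_t})\le\rho)\le C\rho/\sqrt t$.
\end{claim}

\begin{proof}
The function $\chi(w)=(\rho^2+|w|^2)^{1/2}$ is convex and $1$-Lipschitz, and its Hessian is at least $c/\rho$ on $\{|w|\le2\rho\}$. So the generator applied to $\chi(\Phi(\cdot)-\Phi(X_0))$ is at least $(c/\rho)\ind_{\{d_\Phi(X_0,\cdot)\le\rho\}}-\trel^{-1/2}$. Since $\E\, d_\Phi(X_0,X_v)^2\le v$, Dynkin's formula at time $\xi_t$ gives
\[
\frac{ct}\rho\,\pr(d_\Phi(X_0,X_{\xi_t})\le\rho)\le\sqrt t+t\,\trel^{-1/2}\le2\sqrt t.\qedhere
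\]
\end{proof}

The next lemma is the only place where Theorem \ref{thm:tt} is used. We apply the moderate growth argument of Diaconis and Saloff-Coste \cite{DSC} to an auxiliary graph, so that the constants do not depend on the degree.

\begin{lemma}\label{lem:heat}
There exist $A,C$ depending only on $\alpha$ such that if $\kappa\le n^{1/2-\alpha}$ and $s\ge n^{1/2-\alpha/4}$, then $np_s\le C(1+\trel/s)^A$.
\end{lemma}

\begin{proof}
Since $np_s\le1+ne^{-s/\trel}$, we may assume that $\trel\ge n^{1/2-\alpha/3}$. As $1/n\le p_r\le1$, the pigeonhole principle gives $r\in[n^{1/2-3\alpha/4},n^{1/2-\alpha/2}]$ with $p_r\le Cp_{2r}$. The unit vectors $f(x)=p_r(x,\cdot)/\sqrt{p_{2r}}$ then have $\Gamma_f\le C/r$ and $D_f\le C/r^2$. In particular $f$ changes by at most $1/4$ along an edge of $G$.

Let $G'$ be the graph on $V$ joining distinct $x,y$ when $|f(x)-f(y)|\le1$. It is connected and vertex-transitive. Denote its metric by $d'$ and its diameter by $D$. Consider the successive times at which $f(X)$ has moved by at least $1/2$. Between two of them $X$ stays within one step of $G'$ from its position at the earlier time. By \eqref{eq:moment}, each gap is at least $cr$ with conditional probability at least $1/2$. Hence
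\begin{equation}\label{eq:dprime}
\E\, d'(X_0,X_r)^2\le C .
\end{equation}

For $\lambda\ge\lambda_2$ let $N(\lambda)$ be the number of eigenvalues in $(0,\lambda]$. Let $g(x)$ be the projection of $\ind_x$ onto the corresponding eigenspaces, scaled to unit length. Then $\E_x|g(X_r)-g(x)|^2\le2\lambda r$. If $x,y$ are adjacent in $G'$, then
\[
\sum_z\min\{p_r(x,z),p_r(y,z)\}\ge\frac{p_{2r}(x,y)}{p_r}\ge\frac{p_{2r}}{2p_r}\ge c,
\]
and so $|g(x)-g(y)|\le C\sqrt{\lambda r}$. Take $\lambda=\lambda_2$. Since $\sum_xg(x)=0$, we get $\trel\le CrD^2$, and hence $D\ge n^{\alpha/13}$. So Theorem \ref{thm:tt} applies to $G'$.

Balls of radius $D/4$ in $G'$ thus have at least $cn$ vertices, and $d'(x,\cdot)$ has variance at least $cD^2$ under $\mu$. By \eqref{eq:dprime} and the spectral theorem, $(1-e^{-r/\trel})D^2\le C$, that is, $rD^2\le C\trel$. Next, $\sum_y\langle g(x),g(y)\rangle^2=n/N(\lambda)$, and $\langle g(x),g(y)\rangle\ge1/2$ when $d'(x,y)\le c/\sqrt{\lambda r}$. Theorem \ref{thm:tt} now gives $N(\lambda)\le C(1+\lambda\trel)^A$ for $\lambda\le c/r$. The lemma follows from $np_s=1+\int_0^\infty N(\lambda)se^{-\lambda s}d\lambda$, because the range $\lambda>c/r$ contributes at most $ne^{-cs/r}\le C$.
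\end{proof}

\subsection{Growth below the relaxation time}\label{sec:below}

In this subsection and the next, $t$ is a large $a$-regular time and constants depend only on $a$. We abbreviate $h=h(t)$, $m=m(t)$ and $\eta=\eta_t$. For an edge $e$ of an oriented path $S$, we denote by $S_e^-$ and $S_e^+$ the parts before and after $e$.

Let $\delta_1$ be the constant of Theorem \ref{thm:regular}(2) for $\eps=1/2$, and let \emph{thick} mean $\delta_1$-thick. Given $T_o$ with $\#T_o\le m/\delta_1$, each of its thick edges lies on $\eta$ with probability at least $\delta_1^4$. Together with Lemma \ref{lem:height} and Cauchy--Schwarz, this gives $c_0>0$ such that for every event $\mathcal A$,
\begin{equation}\label{eq:thick}
\E[\text{number of thick edges of }\eta]\ge c_0h,\qquad \E[|\eta|;\mathcal A]\le Ch\sqrt{\pr(\mathcal A)} .
\end{equation}
A vertex is \emph{attached} to $A\subseteq\eta$ if its future first meets $\eta$ in $A$. By Wilson's algorithm,
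\begin{equation}\label{eq:attach}
\E[\text{number of vertices attached to }A\mid\eta]=e^t_\eta(A)\le\Vol_t(A).
\end{equation}

\begin{lemma}\label{lem:below}
There is $C=C(a)$ such that every $a$-regular $t\in[C\kappa,\trel]$ satisfies $L\ge C^{-1}h(t)\sqrt{\trel/t}$.
\end{lemma}

All times chosen in the proof are fixed multiples of $t$. Hence \eqref{eq:moment} and Claim \ref{cl:smallball} apply to them once $t/\kappa$ is large. Given constants $\delta_2,\delta_3\in(0,1)$, put $\rho=\delta_2\sqrt t$. We call a path $\gamma$ starting at $x$ \defn{spread} if both of the sets
\[
\gamma^{\rm near}=\{z\in\gamma:d_\Phi(x,z)\le\rho\},\qquad \gamma^{\rm far}=\{z\in\gamma:d_\Phi(x,z)\ge4\rho\}
\]
have $\Vol_t$ at least $\delta_3m$.

\begin{claim}\label{cl:spread}
We can choose $\delta_2,\delta_3$ so that the expected number of edges $e$ of $\eta$ for which $\eta_e^-$ is spread and $\harm_\eta(\eta_e^+)\ge1/2$ is at least $c_0h/4$.
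\end{claim}

\begin{proof}
The law of $(T_o,\eta)$ is invariant under reversal of $\eta$. So the expected number of thick edges with $\harm_\eta(\eta^+_e)\ge1/2$ is at least $c_0h/2$. It suffices to show that the expected number of thick edges for which $\eta_e^-$ is not spread is at most $c_0h/4$. Fix a small $\eps>0$. For $x,z$ in the same tree of $F_t$, let $x\wedge z$ be the vertex where their futures merge.

Call $x$ \emph{crowded} if more than $\eps m$ vertices $z$ of its tree have $d_\Phi(x,z)\le8\rho$. The root is uniform in $T_o$, so Claim \ref{cl:smallball} gives
\[
\pr(o\text{ is crowded})\le\pr(\#T_o>16m/\eps)+16\eps^{-2}\,\pr\big(d_\Phi(o,\rt(o))\le8\rho\big)\le2\eps
\]
when $\delta_2$ is small. This fixes $\delta_2$.

Call $z$ a \emph{companion} of $x$ if it is in the same tree and the future of $x$ up to $x\wedge z$ stays within $d_\Phi$-distance $\rho$ of $x$. Call $x$ \emph{lonely} if it has fewer than $\delta'm$ companions. By \eqref{eq:moment} there is a small multiple $s$ of $t$ such that, with probability at least $1-\eps$, we have $\xi_t>s$ and $\diam\Phi(X[0,s])\le\rho$. Apply Lemma \ref{lem:hit} at a much smaller multiple of $t$, recalling that $m(v)/v^2$ decreases. We obtain a constant $\Lambda\geq1$ such that $\pr(\tau_{S_k}>s)\le\eps$ for $k=\lceil\Lambda n/m\rceil$. By Wilson's algorithm, with probability at least $1-2\eps$ some $v_i$ with $i\le k$ is a companion of $o$. Given that $o$ is lonely, this has probability at most $2\Lambda\delta'$. So we can fix $\delta'\le\eps$ with $\pr(o\text{ is lonely})\le3\eps$.

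Now fix the rooted forest and a thick edge $e$. Let $V_e$ be the set of vertices whose futures use $e$, and let $e^-$ be the endpoint of $e$ in $V_e$. Let $Z$ consist of the uncrowded $x\in V_e$ for which fewer than $\delta'm$ vertices $z\in V_e$ have $d_\Phi(x,x\wedge z)\ge4\rho$. If $d_\Phi(x,z)>8\rho$, then $x\wedge z$ is at distance at least $4\rho$ from $x$ or from $z$. Counting such pairs in $Z$ gives $\#Z(\#Z-\eps m)\le2\delta'm\,\#Z$, so $\#Z\le3\eps m$. In addition, at most $\eps m$ uncrowded vertices of $V_e$ are within distance $\rho$ of $e^-$. These two exceptional sets make up at most a fraction $4\eps/\delta_1$ of $V_e$.

Suppose that $o\in V_e$ is not crowded, lonely or exceptional. Then at least $\delta'm$ vertices are attached to each of $(\eta_e^-)^{\rm near}$ and $(\eta_e^-)^{\rm far}$. If $\eta^-_e$ is not spread, then by \eqref{eq:attach} this has probability at most $\delta_3/\delta'$ given $\eta$. Summing over $e$ and using \eqref{eq:thick}, the expected number of thick edges for which $\eta_e^-$ is not spread is at most
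\[
Ch\big(\sqrt\eps+\eps/\delta_1+\delta_3/\delta'\big).
\]
We choose $\eps$, and then $\delta_3$, to make this at most $c_0h/4$.
\end{proof}

The next claim says that a set containing a spread path often separates two random vertices, and that its harmonic measure cannot concentrate on a short piece of the walk.

\begin{claim}\label{cl:good}
For every $\eps>0$ there are constants $B,c,C,\theta>0$, depending on $a$ and $\eps$, and a fixed multiple $s$ of $t$, such that the following has probability at least $1-\eps$. We have $\xi_t\le Bt$, and every $S\subseteq X[0,Bt]$ that contains a spread path satisfies
\begin{enumerate}
\item[(a)] $\Vol_t(S)\le Cm$ and $n\psi(S)\ge c\,m\sqrt{\trel/t}$;
\item[(b)] $\harm_S(S\cap X(I))\le1-2\theta$ for every interval $I\subseteq[0,Bt]$ of length at most $s$.
\end{enumerate}
\end{claim}

\begin{proof}
\emph{The event.} Each of the finitely many requirements below will fail with probability at most $\eps/10$. Choose $B$ so that $\xi_t\le Bt$, and put $R=X[0,Bt]$. By Lemma \ref{lem:vol} and \eqref{eq:moment}, choose $B_1$ so that $\Vol_t(R)\le B_1m$ and $\diam\Phi(R)\le B_1\sqrt t$. By \eqref{eq:moment}, the probability $q$ that $\diam\Phi(X[0,\xi_{t'}])\ge\rho$ is at most $C(t'/\rho^2)^2$. So we may fix a small multiple $t'$ of $t$ with
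\begin{equation}\label{eq:q}
q\le\frac{\delta_3t'}{8B_1t}.
\end{equation}
Let $\Psi(x)=\sK_{t'}^{1/2}\ind_x$. We further require that for all intervals $I$ as in (b),
\begin{equation}\label{eq:blocks}
\diam\Psi(R)^2\le Ct/m,\qquad\diam\Phi(X(I))\le\rho,\qquad\diam\Psi(X(I))^2\,\Vol_{t'}(X(I))\le t'/4 .
\end{equation}
To arrange this, take a multiple $s_1\le t'$ of $t$. Split $\Psi$ into orthogonal parts $\Psi_1$ and $\Psi_2$, carried by the eigenvalues above and at most $1/s_1$ respectively. By \eqref{eq:mass},
\[
|\Psi_1|^2\le\frac{4s_1^2}{t'm(s_1)},\qquad\Gamma_{\Psi_2}\le\frac8{m(s_1)},\qquad D_{\Psi_2}\le\frac{\Gamma_{\Psi_2}}{s_1}.
\]
If $s_1/t$ is small, then Lemma \ref{lem:vol} and a union bound show that with high probability each of the consecutive blocks of $R$ of duration $s_1$ has $\Vol_{s_1}\le\sqrt{t/s_1}\,m(s_1)$. In that case, for $s\le s_1$,
\[
\Vol_{t'}(X(I))\le2(t'/s_1)\sqrt{t/s_1}\;m(s_1).
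\]
So $\Psi_1$ contributes at most $32\sqrt{s_1t}$ to the product in \eqref{eq:blocks}. Fix $s_1$ so that this is at most $t'/8$. The part $\Psi_2$ contributes at most $t'/8$ provided that $\diam\Psi_2(X(I))^2\le zs_1/m(s_1)$, where $z=\sqrt{s_1/t}/16$. By \eqref{eq:moment}, this bound or the middle bound in \eqref{eq:blocks} fails for some $I$ with probability at most
\[
C\,\frac{Bt}s\Big(\frac{s^2}{z^2s_1^2}+\frac{s^2}{\rho^4}\Big),
\]
which is small when $s/t$ is small. The first bound in \eqref{eq:blocks} follows from \eqref{eq:moment}, the bound on $|\Psi_1|$, and $m(s_1)\ge(s_1/t)^2m$.

Now let $S\subseteq R$ contain a spread path, with near and far parts $A_1,A_2$. Let $\nu_i=e^{t'}_{A_i}/\Vol_{t'}(A_i)$. By \eqref{eq:cap} and the monotonicity of $\Vol_t/t$,
\begin{equation}\label{eq:potential}
\sG_{t'}\nu_i(x)\le\frac t{\delta_3m}\,\pr_x(\tau_{A_i}<\xi_{t'})\qquad\text{for all }x .
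\end{equation}

\emph{Proof of (a).} The volume bound is part of the event. Let $\tilde\Phi(x)=\E_x\Phi(X_{\tau_S})$, and let $f(x)$ be the distance from $\tilde\Phi(x)$ to the image under $\Phi$ of the first vertex of the spread path. Then $f\le\rho$ on $A_1$ and $f\ge4\rho$ on $A_2$. By Cauchy--Schwarz, \eqref{eq:split}, \eqref{eq:blocks} and \eqref{eq:potential},
\[
9\rho^2\le\langle\nu_2-\nu_1,f\rangle^2\le\cE(f)\,\langle\nu_2-\nu_1,\cL^+(\nu_2-\nu_1)\rangle\le\cE(\tilde\Phi)\cdot Ct/m .
\]
Thus $\cE(\tilde\Phi)\ge cm$. On the other hand, $\tilde\Phi$ equals $\Phi$ on $S$ and is harmonic elsewhere, so $\cE(\tilde\Phi)=\langle\tilde\Phi,\cL\Phi\rangle$. Since $\sum_x\Phi(x)=0$, for independent uniform $x,y$ and roots in $F^S_\infty$ we get
\[
\cE(\tilde\Phi)=\frac n{\trel}\,\E\big\langle\Phi(\rt(x))-\Phi(\rt(y)),\,\Phi(x)\big\rangle\le\frac n{\trel}\,\psi(S)\cdot B_1\sqrt t\cdot\sqrt{\trel}.
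\]
Comparing the two bounds proves (a).

\emph{Proof of (b).} Write $\sigma=\harm_S$, $Z=S\cap X(I)$ and $w=1-\sigma(Z)$. We may assume that $Z\ne\es$. Since $\diam\Phi(Z)\le\rho$, one of the sets $A_i$ is at $d_\Phi$-distance at least $\rho$ from $Z$. Let $\nu$ be the corresponding measure. As $\cL^+\sigma$ is constant on $S$, \eqref{eq:split} gives
\[
\langle\sigma,\sG_{t'}\sigma\rangle=\langle\sigma,\sG_{t'}\nu\rangle+\langle\nu-\sigma,\sK_{t'}\sigma\rangle .
\]
The left side is at least $(1-w)^2t'/\Vol_{t'}(Z)$ by \eqref{eq:cap}. The first term on the right is at most $(q+w)t/(\delta_3m)$ by \eqref{eq:potential}. Since $|\Psi|$ is constant, the second term is at most
\[
\tfrac12\big(|\Psi|^2-\langle\sigma,\sK_{t'}\sigma\rangle\big)=\tfrac12\operatorname{Var}_\sigma(\Psi)\le\tfrac12\big(\diam\Psi(Z)^2+w\diam\Psi(R)^2\big).
\]
Multiply through by $\Vol_{t'}(Z)/t'$, which is at most $B_1m/t'$. Using \eqref{eq:q} and \eqref{eq:blocks} we obtain $(1-w)^2\le\frac18+\frac18+Cw$. So $w$ is bounded below by a positive constant, which we call $2\theta$.
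\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:below}]
Let $\eta(v)=\LE(X[0,v])$, so that we may take $\eta=\eta(\xi_t)$. Call an edge of $\eta$ \emph{useful} if it is counted in Claim \ref{cl:spread}. By \eqref{eq:thick} we can choose $\eps$ in Claim \ref{cl:good} so that the expected number of useful edges on the event of that claim is at least $c_0h/8$. For a path $S$ satisfying (a), let $Y(S)$ be the number of its edges $e$ with $\harm_S(S_e^+)\in[\theta,1-\theta]$. For other paths let $Y(S)=0$.

Work on the event of Claim \ref{cl:good}, and let $e$ be useful. Let $v_e$ be the last time before $\xi_t$ that $X$ leaves $\eta_e^-$. For $v\in[v_e,\xi_t]$ the path $\eta(v)$ begins with the spread path $\eta_e^-$ followed by $e$, and so it satisfies (a) and (b). Put $A(v)=\eta(v)\setminus\eta_e^-$ and $\pi(v)=\harm_{\eta(v)}(A(v))$. Thus $\pi(v)$ is the probability that a new walk from a uniform vertex hits $A(v)$ before $\eta_e^-$.

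Since $\pi(\xi_t)\ge1/2\geq\theta$, there is a smallest $v\ge v_e$ of the form $\xi_t-is$, with $i\geq0$ an integer, for which $\pi(v)\ge\theta$. If $v-s<v_e$, then $A(v)\subseteq X[v_e,v]$ and (b) gives $\pi(v)\le1-2\theta$. Otherwise $A(v)\subseteq A(v-s)\cup X[v-s,v]$, and so
\[
\pi(v)\le\pi(v-s)+1-2\theta\le1-\theta .
\]
In both cases $e$ is counted by $Y(\eta(v))$. By the lack of memory of $\xi_t$,
\[
\frac{c_0h}8\le\sum_{0\le i\le Bt/s}\E\big[Y(\eta(\xi_t-is));\ \xi_t\ge is\big]\le(1+Bt/s)\,\E Y(\eta).
\]
Hence $\E Y(\eta)\ge ch$. Applying Lemma \ref{lem:twoarm} to each edge gives $\Theta_\infty(S)\ge n\psi(S)\,\theta\,Y(S)$. Lemma \ref{lem:transfer} with $u=\infty$, together with (a), now yields $CmL\ge c\,m\sqrt{\trel/t}\cdot h$.
\end{proof}

\subsection{Growth above the relaxation time}\label{sec:above}

Once the walk is close to mixed, $\Phi$ gives no gain. In this case we show directly that two walks aimed at $\eta$ seldom meet on the way.

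\begin{lemma}\label{lem:above}
There is $C=C(a)$ such that if $t\ge C$ is $a$-regular, $\Lambda\ge C$ and $p_{t/\Lambda}\le\Lambda^{-10}/m(t)$, then $\ell(\Lambda t)\ge C^{-1}\Lambda\,h(t)$.
\end{lemma}

\begin{proof}
Put $s=t/\Lambda$ and $u=\Lambda t$. By \eqref{eq:thick}, \eqref{eq:attach}, Lemma \ref{lem:vol} and Markov's inequality, there are constants $B,\delta$ such that for $S=\eta$ the expected number of edges $e$ with
\begin{equation}\label{eq:balanced}
\Vol_t(S)\le Bm,\qquad e^t_S(S_e^-)\ge\delta m,\qquad e^t_S(S_e^+)\ge\delta m
\end{equation}
is at least $c_0h/2$. We show that for large $\Lambda$, any path $S$ and edge $e$ satisfying \eqref{eq:balanced} have
\begin{equation}\label{eq:goal}
\sum_{x,y}\pr\big(\rt(x)\in S_e^-,\ \rt(y)\in S_e^+\text{ in }F_u^S\big)\ge c\Lambda^2m^2 .
\end{equation}
Since $\Vol_u(S)\le B\Lambda m$, each such edge then contributes at least $c\Lambda m$ to $\Theta_u(S)$, and Lemma \ref{lem:transfer} finishes the proof.

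Entrywise we have $\sG_u\le e^{1/\Lambda}\sG_t+up_s$. So \eqref{eq:cap} gives $\Lambda\Vol_t(S)\le(1+C/\Lambda)\Vol_u(S)$. The nonnegative measure $\Lambda e_S^t-e_S^u$ thus has total mass at most $Cm$, and $e^u_S(S_e^\pm)\ge\delta\Lambda m/2$.

Let $X,Y$ be independent walks from $x,y$, killed at rate $1/u$. Let $J$ be the sum over $x,y$ of the probability that $X$ reaches $S$, and that $Y$ hits $X[0,\tau_S]$ and then reaches $S$. By Wilson's algorithm the left side of \eqref{eq:goal} is at least $(\delta\Lambda m/2)^2-J$. It suffices to prove that $J\le C\sqrt\Lambda\,m\Vol_u(S)$.

Let $\sigma\le\tau_S$ be the first time that $X$ is at a vertex $z$ with $\pr_z(\tau_S<\xi_u)\ge\Lambda^{-2}$. Then
\begin{equation}\label{eq:J}
J\le\sum_x\E_x\big[\Lambda^{-2}\Vol_u(X[0,\xi_u])+\Vol_u(X[\sigma,\tau_S]);\ \tau_S<\xi_u\big].
\end{equation}
For the first term let $R=X[0,\xi_u]$. Define $f(A)=n\,\pr(\varphi A\cap S\ne\es)$, where $\varphi$ is a uniform automorphism, so that $\E f(R)=\Vol_u(S)$. Averaging over automorphisms, and then using Cauchy--Schwarz and Lemma \ref{lem:vol}, gives
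\[
\sum_x\E_x[\Vol_u(R);\tau_S<\xi_u]=\E[\Vol_u(R)f(R)]\le32\,m(u)\Vol_u(S)\le32\Lambda^2m\Vol_u(S).
\]

For the second term, note that $\sum_x\pr_x(\sigma<\xi_u)\le\Lambda^2\Vol_u(S)$. By the Markov property at $\sigma$, it is enough to show that for every $z$,
\[
\E_z\big[(\Vol_u(X[0,\tau_S])-\sqrt\Lambda\,m)_+;\ \tau_S<\xi_u\big]\le C\Lambda^{-2}m .
\]
Splitting the integral in \eqref{eq:mass} at $s$ gives $t^2/m\le3s^2/m(s)+t^2p_s$, so $m(s)\le C\Lambda^{-2}m$. By Lemma \ref{lem:vol}, $\Vol_u(X[0,s])$ has mean at most $Cm$ and exponential tails on that scale. So the event $\{\tau_S\le s\}$ contributes at most $Cme^{-c\sqrt\Lambda}$. The event $\{s<\tau_S<\xi_u\}$ has probability at most $p_s\Vol_u(S)\le B\Lambda^{-9}$. By Cauchy--Schwarz it contributes at most $C\Lambda^{-9/2}m(u)\le C\Lambda^{-5/2}m$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:growth}}\label{sec:growthproof}

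\begin{proof}[Proof of Theorem \ref{thm:growth}]
Let $A$ be as in Lemma \ref{lem:heat}, and define $b$ by $2b=\min\{\alpha/32,\,1/(2A+13)\}$. Since $h(s)\le s$, the function $h(s)s^{-b}$ attains its maximum over $(0,\ts]$ at some $t$. This $t$ is $b$-regular. Put $K=\ts/t$ and $\Lambda=K^{2b}$. It suffices to prove that
\[
K^bh(t)\le Ch(\infty),
\]
and we may assume that $K$ is large.

If $t\le n^{1/2-\alpha/8}$, then \eqref{eq:tstar} and \eqref{eq:cai} give $K^bh(t)\le\ts^b\,t^{1-b}\le\sqrt n\le2L\le2h(\infty)$. So let $t>n^{1/2-\alpha/8}$, which makes $t/\kappa$ large. If $\trel\ge\Lambda t$, then Lemma \ref{lem:below} gives $h(\infty)\ge L\ge cK^bh(t)$.

Finally suppose that $\trel<\Lambda t$. We have $t/\Lambda\ge n^{1/2-\alpha/4}$, so Lemma \ref{lem:heat} gives $np_{t/\Lambda}\le C\Lambda^{2A}$. For $j\ge2$,
\[
1+\lambda_jt\le\lambda_j(\trel+t)\le(2\Lambda/K)(1+\lambda_j\ts),
\]
and therefore $m(t)\le16n\Lambda^2/K^2$ by \eqref{eq:tstar}. Hence $m(t)p_{t/\Lambda}\le C\Lambda^{2A+2}K^{-2}\le\Lambda^{-10}$. Lemma \ref{lem:above} now gives $h(\infty)\ge\ell(\Lambda t)\ge cK^{2b}h(t)$.
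\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

Throughout this section $\kappa\le n^{1/2-\alpha}$, and constants may depend on $\alpha$. Theorems \ref{thm:growth} and \ref{thm:regular}(1) show that for every $\eps>0$ there is $k=k(\alpha,\eps)$ such that, for all $S_0\ne\es$,
\begin{equation}\label{eq:dense}
\pr\big(\text{every future in $F_\infty^{S_0}$ reaches $S_k$ within $\eps h(\infty)$ steps}\big)\ge1-\eps .
\end{equation}
We first use this to compare the lengths that have appeared so far.

\begin{lemma}\label{lem:compare}
We have $L\le h(\infty)\le CL$ and $h(\infty)\le Ch(\ts)$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:dense} with $S_0=\{o\}$ and $\eps=1/10$. As $\E\, d_\cT(o,v_i)=L$, with probability greater than $1/2$ every vertex is within distance $4kL+h(\infty)/10$ of $o$. By Lemma \ref{lem:height}, $\pr(H(\infty)<h(\infty)/5)\le2/5$. Hence $h(\infty)\le40kL$.

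For the last bound put $t=\ts$. Call a path $\gamma$ \emph{good} if $\Vol_t(\gamma)\ge cn$ and $|\gamma|\le Ch(t)$. By Lemmas \ref{lem:height} and \ref{lem:vol}, for suitable constants $\eta_t$ is good with probability bounded below. Domination and \eqref{eq:contain} give $\pr(\gamma\subseteq\cT)\ge W_t(\gamma)\Vol_t(\gamma)$. So the path $S_0$ in $\cT$ from $o$ to an independent uniform vertex is good with probability at least some constant $c_1>0$.

Condition on a good $S_0$. The rest of $\cT$ is then $F_\infty^{S_0}$. By \eqref{eq:cap}, \eqref{eq:split} and \eqref{eq:tstar}, the mean hitting time of $S_0$ from a uniform vertex is
\[
n\min_\sigma\,\langle\sigma,\cL^+\sigma\rangle\le\frac{nt}{\Vol_t(S_0)}+\sum_{j\ge2}\frac1{\lambda_j(1+\lambda_jt)}\le Ct .
\]
By the Aldous--Broder algorithm and Markov's inequality, for $z\ge1$ the future of $v_i$ is longer than $z^2h(t)$ with probability at most $\pr(\tau_{S_0}>zt)+\pr(H(zt)>z^2h(t))\le C/z$. Now apply \eqref{eq:dense} with $\eps=c_1/10$, and take $z$ to be a large multiple of $k$. We find that with unconditional probability at least $c_1/2$, every vertex is within distance $Ch(t)+c_1h(\infty)/10$ of $o$. Since $\pr(H(\infty)<c_1h(\infty)/5)\le2c_1/5$, it follows that $h(\infty)\le Ch(t)$.
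\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have $\diam(\cT)\le2\max_xd_\cT(o,x)$. So the upper bound and the exponential tail follow from Lemmas \ref{lem:height} and \ref{lem:compare}.

For the lower bound we first find many regular times. Subadditivity, Theorem \ref{thm:growth} and Lemma \ref{lem:compare} give
\[
c(s/\ts)L\le h(s)\le C(s/\ts)^bL\qquad\text{for all }s\le\ts .
\]
For $z\in(0,1)$ let $t$ maximize $h(s)s^{-b/2}$ over $(0,z\ts]$. This time is $(b/2)$-regular. Comparing with $s=z\ts$ gives $(t/\ts)^{b/2}\ge cz$. Hence
\begin{equation}\label{eq:scales}
t\ge c(z)\,\ts\qquad\text{and}\qquad c(z)L\le h(t)\le Cz^bL,
\end{equation}
where $c(z)>0$ depends only on $z$ and $\alpha$.

Let $\delta$ be given by Theorem \ref{thm:regular}(2) for $a=b/2$ and $\eps$; it does not depend on $z$. Let $y$ be an independent uniform vertex, and write $\beta(r)=\pr(d_\cT(o,y)\le r)$. For a time $t$ as above put $r=\delta h(t)/3$ and $R=r+h(t)/\delta$. Couple $F_t\subseteq\cT$, and let $o'$ be a uniform vertex of $T_o$. Then $(\cT,o',y)$ has the same law as $(\cT,o,y)$.

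Suppose that $d_\cT(o,y)\le r$ and that $T_o$ is as in Theorem \ref{thm:regular}(2). Then $d_\cT(o',y)\le R$. The two parts of $T_o$ beyond the ends of the thick path are at distance at least $3r$ from each other. So one of them lies entirely at distance more than $r$ from $y$, and $o'$ falls in it with probability at least $\delta^2$. Therefore
\[
\beta(R)-\beta(r)\ge\delta^2(\beta(r)-\eps).
\]
By \eqref{eq:scales} we can choose $\lceil1/(\eps\delta^2)\rceil$ values of $z$, depending only on $\alpha$ and $\eps$, for which the intervals $(r,R]$ are disjoint. For large $n$ all the corresponding times exceed $1/\delta$. Summing the last inequality over these intervals shows that the smallest $r$ has $\beta(r)\le2\eps$. This $r$ is at least $c(\alpha,\eps)L$. Conditioning on $o\ne y$ can only decrease $\beta(r)$, and $\eps$ was arbitrary, so the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tight}]
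The first statement follows from \eqref{eq:dense} with $S_0=\{o\}$ and Lemma \ref{lem:compare}, since for large $n$ the vertices $o,v_1,\dots,v_k$ are close in total variation to independent uniform vertices.

Together with the bound on the diameter, it shows that with high probability $\cT$ is covered by a bounded number of balls of radius $2\eps L$, uniformly in $G$. By Gromov's compactness criterion this gives tightness. The same covering and the law of large numbers show that, for large $k$, the empirical measure of $k$ uniform vertices is close to $\mu$ in the Prokhorov metric of $d_\cT/L$, again with high probability and uniformly in $G$. So $(\cT,d_\cT/L,\mu)$ is uniformly approximated in probability, in the GHP metric, by the subtree spanned by $k$ uniform vertices equipped with their empirical measure. Up to an error $1/L$, which tends to zero by \eqref{eq:cai}, this subtree is a continuous function of the rescaled distances between the $k$ vertices. The last assertion follows.
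\end{proof}

\end{document}
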